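\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CapH}{\operatorname{Cap}_{H}}
\newcommand{\CapD}{\operatorname{Cap}_{\DD}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{colo}[theorem]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}

\title{Onto interpolation and zero sets for the Dirichlet space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the onto interpolating sequences for the Dirichlet space, with no assumption on the associated measure. The condition involves a capacity whose admissible functions are real and have squares satisfying Harnack's inequality. Up to absolute constants this capacity is computed by an explicit recursion on the dyadic tree, and its finiteness characterizes the zero sets of the Dirichlet space. We also show that weak separation and the condenser capacity condition, which describe onto interpolation when the measure is finite, are not sufficient in general, even for zero sets.
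\end{abstract}

\maketitle

\section{Introduction}

An interpolation problem for a space of analytic functions contains a problem about zeros, because the data may vanish at all nodes but one. In the Hardy space this causes no trouble, since Blaschke products are available. In the Dirichlet space it is the main obstacle. The known description of onto interpolating sequences avoids it through a summability hypothesis which guarantees in advance that the nodes form a zero set. In this paper we remove that hypothesis by solving the two problems together.

\subsection{Interpolation in the Hardy and Dirichlet spaces}

Let $\mathcal H$ be a Hilbert space of analytic functions in the unit disc $\DD$ with reproducing kernel $k$. An infinite sequence $\cZ=\{z_i\}$ of distinct points is \emph{onto interpolating} if for every $\{a_i\}\in\ell^2$ there is $f\in\mathcal H$ with $f(z_i)=a_i\|k_{z_i}\|$ for all $i$. It is \emph{universally interpolating} if, in addition, $\{f(z_i)/\|k_{z_i}\|\}\in \ell^2$ for all $f\in\mathcal H$. For $H^2$ the two notions agree, and they were described by Carleson \cite{Carleson58} and by Shapiro and Shields \cite{SS61}.

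The Dirichlet space $\cD$ consists of the analytic functions with
\[
\|f\|_\cD^2:=\|f\|_{H^2}^2+D(f)<\infty,\qquad D(f):=\int_\DD|f'|^2\,dA,
\]
where $dA=dx\,dy/\pi$. We write $\phi_a(z)=(a-z)/(1-\bar az)$ and
\[
\rho(a,z):=\log\frac{1+|\phi_a(z)|}{1-|\phi_a(z)|},\qquad
d(z):=\|k_z\|^2_\cD=\frac1{|z|^2}\log\frac1{1-|z|^2}\approx 1+\rho(0,z).
\]
The \emph{associated measure} of $\cZ$ is $\sum_i\delta_{z_i}/d(z_i)$. We call $\cZ$ \emph{weakly separated} if for some $\varepsilon>0$
\[
\rho(z_i,z_j)\ge\varepsilon\,(1+\rho(0,z_i)),\qquad i\ne j. \tag{WS}
\]
Bishop \cite{Bishop} and Marshall and Sundberg \cite{MS} showed that universal interpolation in $\cD$ amounts to (WS) together with the associated measure being a Carleson measure; see also \cite{Boe,AHMR}.

\subsection{Onto interpolation and the Dirichlet space}

The onto interpolating sequences for $\cD$ form a strictly larger class. Bishop reduced their study to a question about zeros.

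\begin{thm}[{\cite[Theorem 1.2]{Bishop}}]\label{thm:Bishop}
A sequence $\{z_i\}$ is onto interpolating for $\cD$ if and only if there are $C>0$ and $f_i\in\cD$ with $f_i(z_j)=\delta_{ij}$ and $\|f_i\|_\cD^2\le C/d(z_i)$ for all $i,j$.
\end{thm}

Chalmoukis, Dayan and Hartz \cite[Theorem 1.1]{CDH} extended this to all normalized complete Pick spaces. Arcozzi, Rochberg and Sawyer \cite{ARS} solved the analogous problem on a tree. They also found onto interpolating sequences for $\cD$ whose associated measure is infinite. Several sufficient conditions are compared in \cite{Ch23}.

The result closest to ours is due to Chalmoukis \cite{Ch}. Put $z^*=z/|z|$. Let $S(z)$ be the region cut off by the geodesic through $z$ orthogonal to the radius, and let $I_z$ be the arc of $\TT$ which bounds it. Let $S^\gamma(z)$ be the part of $S\big((1-(1-|z|)^\gamma)z^*\big)$ lying in $\{|w|\ge|z|\}$. Denote by $\Delta_r(z)$ the hyperbolic disc of centre $z$ and radius $r$, and by $\CapD(E,F)$ the infimum of $\int_\DD|\nabla u|^2dA$ over functions equal to $1$ on $E$ and to $0$ on $F$. The \emph{capacitary condition} asks for $\gamma<1$ and $C>0$ such that
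\[
\CapD\Big(\Delta_1(z_i),\bigcup_{j\ne i,\ z_j\in S^\gamma(z_i)}I_{z_j}\Big)\le\frac C{d(z_i)}\qquad\text{for all } i. \tag{CC}
\]

\begin{thm}[\cite{Ch}]\label{thm:Ch}
\textup{(a)} If $\sum_i1/d(z_i)<\infty$, then $\cZ$ is onto interpolating for $\cD$ if and only if \textup{(WS)} and \textup{(CC)} hold.

\textup{(b)} An arbitrary sequence satisfies \textup{(WS)} and \textup{(CC)} if and only if it is onto interpolating for the Sobolev space $H_1(\DD)$. This means that there is $\varepsilon>0$ such that for every $\{a_i\}\in\ell^2$ some $u\in H_1(\DD)$ equals $a_i\sqrt{d(z_i)}$ on $\Delta_\varepsilon(z_i)$ for all $i$.
\end{thm}

It is asked at the end of \cite{Ch} whether (a) remains true for infinite measures.

\subsection{Main results}

We shall see that it does not, and that the remedy is to restrict the functions which compete in the definition of capacity.

\begin{defin}
A function $u:\DD\to(0,\infty)$ is a \emph{Harnack function} if
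\[
u(z)^2\le e^{\rho(z,w)}\,u(w)^2,\qquad z,w\in\DD .
\]
Equivalently, $u$ is locally Lipschitz and $|\nabla u|\le u/(1-|z|^2)$ almost everywhere. For a sequence $\cZ$ and a point $a\in\DD$ we set
\[
E(u,\cZ):=\int_\DD|\nabla u|^2dA+\sum_{z\in\cZ}u(z)^2,
\]
and we define the \emph{Harnack capacity}
\[
\CapH(a,\cZ):=\inf\{E(u,\cZ): u \text{ is a Harnack function},\ u(a)=1\}.
\]
\end{defin}

This capacity is conformally invariant and makes no reference to analytic functions. It can also be computed. Let $I$ range over the half-open dyadic arcs of $\TT$, with normalized length $|I|$ and halves $I_+,I_-$. The sets
\[
Q_I:=\{r\zeta:\ \zeta\in I,\ |I|/2<1-r\le|I|\}
\]
partition $\DD$. For a finite sequence $\cZ$, let $n_I$ be the number of its points in $Q_I$. Put $x_I=0$ if $n_J=0$ for all $J\subseteq I$, and define the remaining $x_I$ by
\begin{equation}\label{eq:rec}
x_I=n_I+\Phi(x_{I_+})+\Phi(x_{I_-}),\qquad \Phi(t):=\frac12\Big(t+\frac t{1+t}\Big).
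\end{equation}
Set $X(\cZ):=x_\TT$. For infinite $\cZ$, let $X(\cZ)$ be the supremum over its finite subsequences.

\begin{theorem}\label{thm:A}
For any sequence $\cZ=\{z_i\}$ of distinct points of $\DD$ the following are equivalent.
\begin{enumerate}
\item $\cZ$ is onto interpolating for the Dirichlet space.
\item There is $C>0$ such that $\CapH(z_i,\cZ\setminus\{z_i\})\le C/d(z_i)$ for all $i$.
\item There is $C>0$ such that $X\big(\phi_{z_i}(\cZ\setminus\{z_i\})\big)\le C/d(z_i)$ for all $i$.
\end{enumerate}
\end{theorem}

Neither separation nor finiteness of the measure is assumed. The theorem follows from a two-sided estimate for the extremal quantity
\[
\kappa(a,\cZ):=\inf\{D(f): f\in\cD,\ f(a)=1,\ f \text{ vanishes on }\cZ\}.
\]
Here $\cZ$ may have repetitions, which count as multiplicities, and $\inf\emptyset=\infty$.

\begin{theorem}\label{thm:B}
For every sequence $\cZ$ and every $a\in\DD$ we have $\CapH(a,\cZ)\approx X(\phi_a(\cZ))$. If $|\phi_a(z)|\ge1/2$ for all $z\in\cZ$, then also
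\[
\log\big(1+\kappa(a,\cZ)\big)\approx\CapH(a,\cZ).
\]
The implied constants are absolute.
\end{theorem}

The function $\Phi$ is the mean of two familiar rules. The rule $t\mapsto t/(1+t)$ computes capacities on a tree, as in \cite{ARS}. The rule $t\mapsto t/2$ computes the Blaschke sum $\sum n_I|I|$. For small $t$ we have $\Phi(t)=t-t^2/2+O(t^3)$, so $X$ behaves like a capacity where the sequence is sparse. For large $t$, $\Phi(t)$ is close to $(t+1)/2$, so each arc over which the sequence is dense costs an additional amount comparable to its length. Condition (CC) does not see this cost.

\subsection{Connections with zero sets}

A sequence is a \emph{zero set} for $\cD$ if some $f\in\cD\setminus\{0\}$ vanishes on it. The study of these sets goes back to Carleson \cite{Carleson52}. Shapiro and Shields \cite{SS62} proved that $\sum1/d(z_i)<\infty$ is sufficient, and no weaker condition on the moduli is \cite{NRS}. Other sufficient conditions appear in \cite{Bogdan,KM,HR}. Recently Borichev, El-Fallah and Kellay \cite{BEK} gave a necessary and sufficient condition. It is stated through the kernels of the weighted Dirichlet spaces whose weights come from the extremal functions of the finite subsequences. Theorem \ref{thm:B} gives a criterion which involves only the positions of the points.

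\begin{colo}\label{cor:C}
For any sequence $\cZ$ in $\DD$ the following are equivalent.
\begin{enumerate}
\item $\cZ$ is a zero set for the Dirichlet space.
\item Some Harnack function has finite Dirichlet integral and is square summable on $\cZ$.
\item $X(\cZ)<\infty$.
\end{enumerate}
\end{colo}

For example, the Shapiro--Shields theorem follows from the subadditivity of $X$ (Lemma \ref{lem:basic}). If $F\subset\TT$ is a Carleson set, the Harnack function $\operatorname{dist}(z,F)^{1/2}$ recovers the known fact that Blaschke sequences on the radii ending in $F$ are zero sets (see \cite{Bogdan}).

\subsection{Other results about onto interpolation}

The next theorem answers the question from \cite{Ch}. It also shows that the hypothesis in Theorem \ref{thm:Ch}(a) is sharp, and that it cannot be replaced by the assumption that $\cZ$ is a zero set.

\begin{theorem}\label{thm:D}
Let $\psi$ be a positive function on $[1,\infty)$ tending to $0$ at infinity. There is a zero set $\cZ=\{z_i\}$ for $\cD$ which satisfies \textup{(WS)}, \textup{(CC)} and $\sum_i\psi(d(z_i))/d(z_i)<\infty$, but is not onto interpolating for $\cD$.
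\end{theorem}

By Theorem \ref{thm:Ch}(b), this sequence is onto interpolating for $H_1(\DD)$. Hence the analytic and the Sobolev interpolation problems have different solutions.

\subsection{Organization of the paper}

Section \ref{sec:cap} compares $\CapH$ with $X$. Sections \ref{sec:lower} and \ref{sec:upper} bound $\kappa$ from below and from above in terms of $X$. Theorems \ref{thm:A} and \ref{thm:B} and Corollary \ref{cor:C} are deduced in Section \ref{sec:onto}. In Section \ref{sec:remarks} we recover the sufficiency in Theorem \ref{thm:Ch}(a) from our criterion and prove Theorem \ref{thm:D}.

\subsection{Notation}

We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ if also $B\lesssim A$. Constants are absolute unless we say otherwise. The letters $I,J,K$ denote dyadic arcs. The level of $I$ is $\ell(I)=\log_2(1/|I|)$ and its midpoint is $\zeta_I$. For $I\ne\TT$, the parent of $I$ is $\hat I$ and the other half of $\hat I$ is $I'$. When $I$ is fixed we write $x_\pm$ for $x_{I_\pm}$, and likewise for other quantities. Normalized arc length is denoted by $\sigma$.

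\section{Harnack capacity and the dyadic tree}\label{sec:cap}

\subsection{Elementary properties}

The function $\Phi$ is increasing and concave on $[0,\infty)$, with $\Phi(t)\le t$ and
\begin{equation}\label{eq:inv}
\frac1{\Phi(t)}=\frac1t+\frac1{2+t},\qquad t>0 .
\end{equation}
We write $\Phi^j$ for its $j$-th iterate.

\begin{lem}\label{lem:basic}
\textup{(a)} Each $x_I$ is an increasing and subadditive function of the finite sequence $\cZ$.

\textup{(b)} For $t>0$ and $j\ge1$ we have $(1/t+j/2)^{-1}\le\Phi^j(t)\le(2+t)/j$.

\textup{(c)} Both $\kappa(a,\cZ)$ and $\CapH(a,\cZ)$ equal the supremum of their values over the finite subsequences of $\cZ$.
\end{lem}

\begin{proof}
Part (a) follows by induction towards the root, since $\Phi$ is increasing and subadditive. Part (b) follows by iterating \eqref{eq:inv}.

For (c), suppose that the supremum is finite. Exhaust $\cZ$ by finite subsequences and choose almost extremal functions for them. In the first case they form a normal family. In the second their logarithms are uniformly Lipschitz for $\rho$ and vanish at $a$. In both cases a locally uniform limit of a subsequence is admissible for $\cZ$, and the quantity to be minimized is lower semicontinuous.
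\end{proof}

From now until the end of Section \ref{sec:upper}, $\cZ$ is finite and $X=X(\cZ)$.

We shall use the regions $U_I:=\{z\in\DD:|z-\zeta_I|<10|I|\}$. Since $|\zeta-\zeta_I|\le\pi|I|$ for $\zeta\in \overline I$, we have $U_I\subseteq U_{\hat I}$. Also $U_\TT=\DD$.

\begin{lem}\label{lem:L2}
For any numbers $c_I\ge0$,
\[
\int_\DD\Big(\sum_I\frac{c_I}{|I|}\one_{U_I}\Big)^2dA\lesssim\sum_Ic_I^2 .
\]
\end{lem}

\begin{proof}
A point $z$ lies in boundedly many $U_I$ of each level, and only in those with $|I|>(1-|z|)/10$. Hence $\sum_I|I|^{-1/2}\one_{U_I}(z)\lesssim(1-|z|)^{-1/2}$. By the Cauchy--Schwarz inequality the integrand is at most a constant times
\[
(1-|z|)^{-1/2}\sum_Ic_I^2|I|^{-3/2}\one_{U_I}(z).
\]
Finally, $\int_{U_I}(1-|z|)^{-1/2}dA\lesssim|I|^{3/2}$.
\end{proof}

\subsection{The weights attached to the recursion}

Define
\[
\tau_I:=\frac{x_I}{1+x_I},\qquad w_\TT:=1,\qquad w_I:=\Phi'(x_I)\,w_{\hat I}\quad(I\ne\TT).
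\]

\begin{lem}\label{lem:weights}
The following hold.
\begin{enumerate}
\item For $I\neq\TT$, $w_{\hat I}/2\le w_I\le w_{\hat I}$ and $\log(w_{\hat I}/w_I)\le2\tau_I$.
\item $X=\sum_In_Iw_I+\frac12\sum_{I\ne\TT}w_{\hat I}\tau_I^2$, and $w_Kx_K\le X$ for every $K$.
\item $\sum_{I\subseteq K}(n_I+\tau_I)|I|\le2|K|x_K$ for every $K$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\Phi'(x_I)=1-\tau_I+\tau_I^2/2\in[1/2,1]$. Together with $\log(1/\theta)\le(1-\theta)/\theta$ this gives (1).

Next, $\Phi(t)=t\Phi'(t)+\frac12t^2/(1+t)^2$, so \eqref{eq:rec} becomes
\[
w_Ix_I=n_Iw_I+\sum_\pm\Big(w_\pm x_\pm+\tfrac12w_I\tau_\pm^2\Big).
\]
Thus $w_Ix_I$ decreases along every branch, and iteration gives (2).

Multiplying \eqref{eq:rec} by $|I|$ gives $|I|x_I=n_I|I|+\sum_\pm|I_\pm|(x_\pm+\tau_\pm)$. Therefore
\[
|K|x_K=\sum_{I\subseteq K}n_I|I|+\sum_{I\subsetneq K}\tau_I|I| ,
\]
and (3) follows because $\tau_K\le x_K$.
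\end{proof}

\subsection{Comparison of the two capacities}

\begin{prop}\label{prop:HleX}
$\CapH(0,\cZ)\lesssim X$.
\end{prop}

\begin{proof}
For $\zeta\in\TT$ define a continuous function $\omega_\zeta$ on $(0,\infty)$ as follows. It equals $1$ on $[1,\infty)$, and $\omega_\zeta(|I|)=\sqrt{w_I}$ for every $I\ni\zeta$. On each interval $[|I|,2|I|]$ with $\zeta\in I\ne\TT$, it is a multiple of a power of the variable. By Lemma \ref{lem:weights}(1) the exponent $\frac12\log_2(w_{\hat I}/w_I)$ is nonnegative and at most $\min\{1/2,2\tau_I\}$.

Put $u_\zeta(z)=\omega_\zeta(|z-\zeta|)$. Then $u_\zeta(0)=1$, and $u_\zeta$ is a Harnack function because
\[
|\nabla\log u_\zeta|\le\frac1{2|z-\zeta|}\le\frac1{1-|z|^2}.
\]
If $\zeta\in I\ne\TT$ and $|I|<|z-\zeta|<2|I|$, then $z\in U_I$ and $|\nabla u_\zeta(z)|\le2\tau_I\sqrt{w_{\hat I}}/|I|$. So, almost everywhere,
\begin{equation}\label{eq:grad}
|\nabla u_\zeta|\le2\sum_{I\ne\TT}\frac{\tau_I\sqrt{w_{\hat I}}}{|I|}\one_{U_I}.
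\end{equation}

Let $u$ be the minimum of $u_1$ and the finitely many functions $u_{z^*}$, $z\in\cZ\setminus\{0\}$. It is a Harnack function with $u(0)=1$, and it also satisfies \eqref{eq:grad}. For $z\in\cZ\cap Q_I$ we have $u(z)^2\le w_I$, since $1-|z|\le|I|$ and each $\omega_\zeta$ is nondecreasing. Lemmas \ref{lem:L2} and \ref{lem:weights}(2) now give $E(u,\cZ)\lesssim X$.
\end{proof}

For the converse, choose a hyperbolic disc $\Delta_I$ of fixed radius which contains all points within distance $1$ of $Q_I\cup Q_{\hat I}$ (of $Q_\TT$, if $I=\TT$). These are Euclidean discs of radius $\approx|I|$, and they have bounded overlap. If $a_I$ denotes the mean over $Q_I$ of a function $u\in H_1(\DD)$, Poincar\'e's inequality on the discs $\Delta_I$ yields
\begin{equation}\label{eq:poincare}
\sum_{I\ne\TT}(a_I-a_{\hat I})^2\lesssim\int_\DD|\nabla u|^2dA .
\end{equation}
We also record a form of the Cauchy--Schwarz inequality. For $t,\lambda>0$ and real $\alpha,\beta$,
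\begin{equation}\label{eq:CS}
\Big(\frac1t+\frac1\lambda\Big)^{-1}\alpha^2\le t\beta^2+\lambda(\alpha-\beta)^2 .
\end{equation}

\begin{prop}\label{prop:XleH}
If $u$ is a Harnack function and $z\in Q_K$, then $u(z)^2x_K\lesssim E(u,\cZ)$. In particular $X\lesssim\CapH(0,\cZ)$.
\end{prop}

\begin{proof}
We may assume that $E(u,\cZ)<\infty$. Let $a_I$ be the mean of $u$ over $Q_I$. The sets $Q_I$ have bounded hyperbolic diameter, so $u\approx a_I$ on $Q_I$. With \eqref{eq:poincare} this gives
\[
\cE:=\sum_In_Ia_I^2+\sum_{I\ne\TT}(a_I-a_{\hat I})^2\lesssim E(u,\cZ).
\]
If $\zeta\in I\subseteq J$, the points $(1-|I|)\zeta\in Q_I$ and $(1-|J|)\zeta\in Q_J$ are at distance at most $\log(2|J|/|I|)$. Hence there is an absolute constant $L$ such that
\begin{equation}\label{eq:quasi}
a_J^2|I|/|J|\le La_I^2,\qquad I\subseteq J .
\end{equation}

Define $v_I>0$ by $v_I^2:=\max_{J\supseteq I}a_J^2|I|/|J|$. Then $a_I^2\le v_I^2\le La_I^2$ and $v_I^2\ge v_{\hat I}^2/2$. We claim that
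\begin{equation}\label{eq:excess}
\sum_I(v_I-a_I)^2\lesssim\cE .
\end{equation}
Fix an integer $m$ with $2^m\ge2L$. If $v_I>a_I$, then $v_I^2=a_J^2|I|/|J|$ for some $J\supsetneq I$. Let $\tilde I=J$ if $J$ is at most $m$ generations above $I$. Otherwise let $\tilde I$ be the $m$-th ancestor of $I$. In the first case clearly $a_{\tilde I}^2\ge2v_I^2$. In the second, \eqref{eq:quasi} gives $a_{\tilde I}^2\ge2^mv_I^2/L\ge2v_I^2$. Thus in both cases
\[
(\sqrt2-1)(v_I-a_I)\le a_{\tilde I}-a_I .
\]
The right side is a sum of at most $m$ increments of $a$, and each increment occurs for boundedly many $I$. This proves \eqref{eq:excess}. Consequently
\[
\sum_In_Iv_I^2+\sum_{I\ne\TT}(v_I-v_{\hat I})^2\lesssim\cE .
\]

Now let $\theta\in[1/2,1]$ and $s=\sqrt{2\theta-1}$. By \eqref{eq:CS} we have $t/(1+t)\le s^2t+(1-s)^2$, and $1-s\le1-s^2=2(1-\theta)$. Therefore $\Phi(t)\le\theta t+2(1-\theta)^2$. Taking $\theta=v_I^2/v_{\hat I}^2$ and using $1-\theta\le2(1-\sqrt\theta)$, we obtain
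\[
v_{\hat I}^2\,\Phi(x_I)\le v_I^2x_I+8(v_I-v_{\hat I})^2
\]
when $v_I\le v_{\hat I}$. When $v_I>v_{\hat I}$ the same inequality follows from $\Phi(t)\le t$. Inserting it in \eqref{eq:rec} and iterating below $K$, we get
\[
v_K^2x_K\le\sum_{I\subseteq K}n_Iv_I^2+8\sum_{I\subsetneq K}(v_I-v_{\hat I})^2\lesssim E(u,\cZ).
\]
Since $u(z)\approx a_K\le v_K$, the proof is complete.
\end{proof}

\section{A lower bound for the Dirichlet integral}\label{sec:lower}

Our starting point is Carleson's formula \cite{Carleson60} (see also \cite{RS}), which has often been applied to zero sets, for instance in \cite{KM,BEK}. Let $f\in\cD\setminus\{0\}$ vanish on $\cZ$, and let $p=\log|f|^2\in L^1(\TT)$. If we drop the nonnegative terms due to the singular factor and to the other zeros of $f$, the formula reads
\begin{multline}\label{eq:Carleson}
D(f)\ge\sum_{z\in\cZ}\int_\TT\frac{1-|z|^2}{|\zeta-z|^2}\,e^{p(\zeta)}\,d\sigma(\zeta)\\
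+\frac12\int_\TT\int_\TT\frac{(e^{p(\zeta)}-e^{p(\eta)})(p(\zeta)-p(\eta))}{|\zeta-\eta|^2}\,d\sigma(\zeta)\,d\sigma(\eta).
\end{multline}

We first transfer this inequality to the tree. Set
\[
G_I:=\exp\Big(\frac1{|I|}\int_Ip\,d\sigma\Big),\qquad b_I:=\sum_{J\subseteq I}n_J\frac{|J|}{|I|},\qquad g_I:=G_Ie^{-b_I}.
\]
Since $G_I=\sqrt{G_+G_-}$ and $b_I=n_I+(b_++b_-)/2$, we have
\begin{equation}\label{eq:geom}
g_I=e^{-n_I}\sqrt{g_+g_-}.
\end{equation}
In particular $\delta_I:=g_++g_--2g_I$ is nonnegative.

\begin{lem}\label{lem:discrete}
$\sum_I\delta_I\lesssim D(f)$.
\end{lem}

\begin{proof}
For real $s,t$ put
\[
\Psi(s,t):=e^t-e^s-e^s(t-s)=\int_t^se^r(r-t)\,dr\ge0 .
\]
Then $(e^s-e^t)(s-t)=\Psi(s,t)+\Psi(t,s)\ge\Psi(s,t)$. The function $\Psi(s,\cdot)$ is convex. The function $s\mapsto\Psi(\max\{s,t\},t)$ is convex as well, and it does not exceed $\Psi(s,t)$. Comparing derivatives in $s$ shows that $\Psi(s,t)\ge(e^{s/2}-e^{t/2})^2$ for $s\ge t$.

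Fix $I$ and label its halves so that $G_+\ge G_-$. Apply Jensen's inequality first in $\eta\in I_-$ and then in $\zeta\in I_+$. It follows that the mean over $I_+\times I_-$ of the numerator in the double integral of \eqref{eq:Carleson} is at least
\[
\Psi(\log G_+,\log G_-)\ge\big(\sqrt{G_+}-\sqrt{G_-}\big)^2 .
\]
The sets $I_+\times I_-$ are pairwise disjoint, have measure $|I|^2/4$, and satisfy $|\zeta-\eta|\le2\pi|I|$. Hence
\begin{equation}\label{eq:first}
\sum_I\big(\sqrt{G_{I_+}}-\sqrt{G_{I_-}}\big)^2\lesssim D(f).
\end{equation}

Next let $z\in Q_J$. The arc $J$ and the arcs $I'$ with $J\subseteq I\ne\TT$ are pairwise disjoint. The Poisson kernel of $z$ is $\gtrsim1/|J|$ on $J$ and $\gtrsim|J|/|I|^2$ on $I'$. By Jensen's inequality, the term of $z$ in \eqref{eq:Carleson} is therefore at least a constant times $G_J+\sum_{J\subseteq I\ne\TT}G_{I'}|J|/|I|$. Summing over $\cZ$ gives
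\begin{equation}\label{eq:second}
\sum_I\big(n_IG_I+G_{I_+}b_{I_-}+G_{I_-}b_{I_+}\big)\lesssim D(f).
\end{equation}

Finally, by \eqref{eq:geom},
\[
\delta_I=\big(\sqrt{g_+}-\sqrt{g_-}\big)^2+2(1-e^{-n_I})\sqrt{g_+g_-},
\]
and the last term is at most $2n_IG_I$. Still assuming $G_+\ge G_-$, write
\[
\sqrt{g_+}-\sqrt{g_-}=\big(\sqrt{G_+}-\sqrt{G_-}\big)e^{-b_+/2}+\sqrt{G_-}\big(e^{-b_+/2}-e^{-b_-/2}\big).
\]
The square of the last bracket is at most its modulus, which is at most $(b_++b_-)/2$. Thus
\[
\delta_I\le2\big(\sqrt{G_+}-\sqrt{G_-}\big)^2+G_-b_++G_+b_-+2n_IG_I ,
\]
and the lemma follows from \eqref{eq:first} and \eqref{eq:second}.
\end{proof}

\begin{prop}\label{prop:lower}
$X\lesssim\log(1+\kappa(0,\cZ))$.
\end{prop}

\begin{proof}
Let $f\in\cD$ vanish on $\cZ$ and satisfy $f(0)=1$. For $z\in Q_J$ we have $|z|^2\le e^{-2(1-|z|)}\le e^{-|J|}$. Jensen's formula then gives
\[
1=|f(0)|^2\le G_\TT\prod_{z\in\cZ}|z|^2\le g_\TT .
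\]
Put
\[
e_I:=\sum_{J\subseteq I}\delta_J,\qquad y_I:=\log\Big(1+\frac{e_I}{g_I}\Big)\ge0 .
\]
We show that $2y$ is a supersolution of \eqref{eq:rec}.

Fix $I$ and let $\bar y=(y_++y_-)/2$. From $e_I=e_++e_-+\delta_I$, the inequality of arithmetic and geometric means, and \eqref{eq:geom}, we get
\[
e_I+2g_I=g_+e^{y_+}+g_-e^{y_-}\ge2g_Ie^{n_I+\bar y}.
\]
Therefore
\[
e^{y_I}\ge2e^{n_I+\bar y}-1\ge e^{n_I+\bar y}\big(2-e^{-\bar y}\big).
\]
The inequalities $1-e^{-t}\ge t/(1+t)$ and $\log(1+t)\ge t/(1+t)$ combine to give $\log(2-e^{-t})\ge t/(1+2t)$ for $t\ge0$. Using the concavity of $\Phi$ in the last step, we find
\[
2y_I\ge2n_I+2\bar y+\frac{2\bar y}{1+2\bar y}=2n_I+2\Phi(2\bar y)\ge n_I+\Phi(2y_+)+\Phi(2y_-).
\]
At all sufficiently deep levels $x_I=0\le2y_I$, so induction towards the root gives $x_I\le2y_I$ for every $I$. By Lemma \ref{lem:discrete} and $g_\TT\ge1$,
\[
X\le2y_\TT\le2\log(1+CD(f))\lesssim\log(1+D(f)).\qedhere
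\]
\end{proof}

\section{Constructing functions with prescribed zeros}\label{sec:upper}

We multiply the Blaschke product of $\cZ$ by the exponential of a sum of simple fractions, one for each arc. Outer functions of this form are classical in the theory of Carleson sets \cite{Carleson52b,TW}. In our case the recursion supplies the coefficients.

\begin{prop}\label{prop:upper}
If $|z|\ge1/2$ for all $z\in\cZ$, then $\log(1+\kappa(0,\cZ))\lesssim X$.
\end{prop}

\begin{proof}
Let $B$ be the Blaschke product of $\cZ$, and set
\[
h(z):=\sum_I\frac{\tau_I|I|}{1+|I|-\overline{\zeta_I}z},\qquad f:=Be^{-Mh},\qquad M:=363 .
\]
The sum is finite, so $f\in\cD$. For $\lambda\in\cZ\cap Q_I$ we have $\log(1/|\lambda|)\le2|I|$. Lemma \ref{lem:weights}(3) with $K=\TT$ therefore gives
\begin{equation}\label{eq:f0}
|f(0)|\ge e^{-CX}.
\end{equation}

Each term of $h$ has nonnegative real part. On $U_I$, the real part of the term of $I$ is at least $\tau_I/121$. The regions $U_I$ are nested, so by Lemma \ref{lem:weights}(1)
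\[
\Re h\ge\frac1{121}\sum_{I\supseteq K}\tau_I\ge\frac1{242}\log\frac1{w_K}\qquad\text{on }U_K .
\]
In other words,
\begin{equation}\label{eq:small}
|e^{-Mh}|\le w_K^{3/2}\qquad\text{on }U_K .
\end{equation}

We turn to the derivative. We have
\[
|B'(z)|+|h'(z)|\le\sum_I\Big(\sum_{\lambda\in\cZ\cap Q_I}\frac{2|I|}{|1-\bar\lambda z|^2}+\frac{\tau_I|I|}{|1+|I|-\overline{\zeta_I}z|^2}\Big).
\]
Fix $z$. For each $I$, let $K$ be the smallest dyadic arc containing $I$ for which $z\in U_K$. We claim that both $|1-\bar\lambda z|$ and $|1+|I|-\overline{\zeta_I}z|$ are at least $|K|/2$. If $K=I$ this is clear. Otherwise let $J$ be the half of $K$ containing $I$, so that $z\notin U_J$. Then $|z-\zeta|\ge(10-\pi)|J|$ for all $\zeta\in J$. The claim follows from
\[
|1-\bar\lambda z|\ge|\lambda^*-z|-|J|,\qquad |1+|I|-\overline{\zeta_I}z|\ge|\zeta_I-z| .
\]
Grouping the arcs $I$ according to $K$ and applying Lemma \ref{lem:weights}(3), we obtain
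\[
|B'|+|h'|\lesssim\sum_K\frac{\one_{U_K}}{|K|^2}\sum_{I\subseteq K}(n_I+\tau_I)|I|\lesssim\sum_K\frac{x_K}{|K|}\one_{U_K}.
\]
Together with \eqref{eq:small} this shows that
\[
|f'|\lesssim\sum_K\frac{w_K^{3/2}x_K}{|K|}\one_{U_K}.
\]

By Lemma \ref{lem:weights}(2) we have $w_K(1+x_K)\le1+X$ and $\sum_Kw_K\tau_K^2\le2X+\tau_\TT^2\le3X$. Lemma \ref{lem:L2} now yields
\[
D(f)\lesssim\sum_Kw_K^3x_K^2=\sum_Kw_K\tau_K^2\,\big(w_K(1+x_K)\big)^2\le3X(1+X)^2 .
\]
In view of \eqref{eq:f0}, the function $f/f(0)$ shows that
\[
\kappa(0,\cZ)\le CX(1+X)^2e^{CX}\le e^{C'X}-1 .\qedhere
\]
\end{proof}

\section{Onto interpolation in \texorpdfstring{$\cD$}{D} for arbitrary sequences}\label{sec:onto}

\begin{proof}[Proof of Theorem \ref{thm:B}]
By conformal invariance we may take $a=0$, and by Lemma \ref{lem:basic}(c) we may take $\cZ$ finite. The first assertion is given by Propositions \ref{prop:HleX} and \ref{prop:XleH}. The second then follows from Propositions \ref{prop:lower} and \ref{prop:upper}.
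\end{proof}

Recall that a function in $\cD$ remains in $\cD$ when one of its zeros is divided out. Hence, for $a\notin\cZ$, we have $\kappa(a,\cZ)<\infty$ exactly when $\cZ$ is a zero set. Likewise, by homogeneity, $\CapH(a,\cZ)<\infty$ exactly when condition (2) of Corollary \ref{cor:C} holds.

\begin{proof}[Proof of Corollary \ref{cor:C}]
All three conditions fail if infinitely many points lie in $Q_\TT=\{|z|<1/2\}$. If only finitely many do, deleting them affects none of the conditions. After this deletion, apply Theorem \ref{thm:B} with $a=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Conditions (2) and (3) are equivalent by Theorem \ref{thm:B}. Write
\[
\kappa_i=\kappa(z_i,\cZ\setminus\{z_i\}),\qquad c_i=\CapH(z_i,\cZ\setminus\{z_i\}).
\]
We shall use the standard estimate
\begin{equation}\label{eq:osc}
|f(z)-f(w)|^2\le D(f)\log\frac1{1-|\phi_z(w)|^2},
\end{equation}
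which for $z=0$ is the Cauchy--Schwarz inequality for the Taylor coefficients. A function admissible for $\kappa_i$ vanishes at $z_1$ or at $z_2$. By \eqref{eq:osc} it satisfies $\|f\|_\cD^2\le CD(f)$, where $C$ depends only on $z_1$ and $z_2$. Theorem \ref{thm:Bishop} therefore shows that (1) is equivalent to $\sup_id(z_i)\kappa_i<\infty$. It remains to prove that
\[
\sup_id(z_i)\kappa_i<\infty\iff\sup_id(z_i)c_i<\infty .
\]

Assume either side. By Corollary \ref{cor:C} and the remarks preceding its proof, $\cZ$ is a zero set and all the numbers $\kappa_i$ and $c_i$ are finite. In particular $d(z_i)\to\infty$, so one of the sequences $\kappa_i$, $c_i$ tends to $0$.

If $|\phi_{z_i}(z_j)|<1/2$ for some $j\ne i$, then $\kappa_i\ge1$ by \eqref{eq:osc}, and $c_i\ge1/3$ by the definition of a Harnack function. So this happens for only finitely many $i$. For all other $i$, Theorem \ref{thm:B} gives $\log(1+\kappa_i)\approx c_i$. Hence both sequences tend to $0$ and $\kappa_i\approx c_i$ for large $i$. The other side follows.
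\end{proof}

\section{The capacitary condition revisited}\label{sec:remarks}

\subsection{Sequences of finite measure}

The next proposition explains why the Harnack constraint is invisible when the associated measure is finite. Passing to arcs of half the level, as we do in the proof, is the tree version of the blow up used in \cite{Bishop,ARSW,Ch}.

\begin{prop}\label{prop:finite}
Let $\cZ$ be a finite sequence in $\{|z|\ge3/4\}$ and let $\mu=\sum_{n_I>0}n_I/\ell(I)$. For any real numbers $a_I$ with $a_\TT=1$,
\[
X(\cZ)\lesssim(1+\mu)\,\cE,\qquad\text{where}\quad \cE:=\sum_{I\ne\TT}(a_I-a_{\hat I})^2+\sum_{n_I>0}a_I^2 .
\]
\end{prop}

\begin{proof}
If $n_I>0$, then $\ell(I)\ge2$. Let $I^\flat$ be the ancestor of $I$ of level $\lfloor\ell(I)/2\rfloor$, and let $\cJ$ be the family of maximal arcs among the $I^\flat$. Suppose that $K$ contains an arc of $\cJ$. Every $I\subseteq K$ with $n_I>0$ then has $I^\flat\subseteq K$, and so $\ell(I)\ge2\ell(K)$. Hence $n_K=0$, and Lemma \ref{lem:basic} gives
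\begin{equation}\label{eq:bounded}
x_K\le\sum_{I\subseteq K,\ n_I>0}\frac{3n_I}{\ell(I)-\ell(K)}\le6\mu .
\end{equation}

Put $\lambda=2+6\mu$. Split $\cJ$ into $\cJ_1=\{J:a_J>1/2\}$ and $\cJ_2=\cJ\setminus\cJ_1$. Split $\cZ$ accordingly into $\cZ_1$ and $\cZ_2$, by the arc of $\cJ$ which contains $z^*$.

For $J\in\cJ$ choose $I$ with $n_I>0$ and $I^\flat=J$. The path from $J$ to $I$ has at most $2\ell(J)$ edges, so
\[
a_J^2\le2a_I^2+4\ell(J)\sum_{I\subseteq K\subsetneq J}(a_K-a_{\hat K})^2 .
\]
These paths are disjoint, whence $\sum_{J\in\cJ}a_J^2/\ell(J)\le4\cE$. By Lemma \ref{lem:basic} and \eqref{eq:bounded},
\[
X(\cZ_1)\le\sum_{J\in\cJ_1}\Phi^{\ell(J)}(x_J)\le\lambda\sum_{J\in\cJ_1}\frac1{\ell(J)}\le16\lambda\cE .
\]

Now let $v_I=\max\{2a_I-1,0\}$, so that $v_\TT=1$ and $v_J=0$ for $J\in\cJ_2$. Let $\tilde x\le x$ be the solution of \eqref{eq:rec} for $\cZ_2$. If $K\ne\TT$ contains an arc of $\cJ_2$, then \eqref{eq:inv}, \eqref{eq:CS} and \eqref{eq:bounded} give
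\[
v_{\hat K}^2\,\Phi(\tilde x_K)\le v_K^2\tilde x_K+\lambda(v_K-v_{\hat K})^2 .
\]
Iterating from $\TT$ down to the arcs of $\cJ_2$, we get $X(\cZ_2)\le4\lambda\cE$. Subadditivity completes the proof.
\end{proof}

Let us deduce the sufficiency in Theorem \ref{thm:Ch}(a) from the non-analytic part (b). In this paragraph and the next, constants may depend on the sequence. Suppose that $\cZ$ has finite measure and satisfies (WS) and (CC). By part (b) and the open mapping theorem, there are real $u_i\in H_1(\DD)$, equal to $\delta_{ij}$ on $\Delta_\varepsilon(z_j)$, with $\int|\nabla u_i|^2dA\lesssim1/d(z_i)$. Fix $i$, let $\cZ^i=\phi_{z_i}(\cZ\setminus\{z_i\})$, and let $a_I$ be the mean of $u_i\circ\phi_{z_i}$ over $Q_I$. Poincar\'e's inequality on the discs $\Delta_I$ gives
\[
(a_\TT-1)^2+\sum_{I\ne\TT}(a_I-a_{\hat I})^2+\sum_{Q_I\cap\cZ^i\ne\emptyset}a_I^2\lesssim\frac1{d(z_i)} .
\]

For large $i$ we thus have $a_\TT\ge1/2$. By (WS), for large $i$ we also have $\cZ^i\subset\{|z|\ge3/4\}$ and
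\[
\mu\lesssim\sum_{j\ne i}\frac1{\rho(z_i,z_j)}\lesssim\sum_j\frac1{d(z_j)}<\infty
\]
for every finite subsequence of $\cZ^i$. Proposition \ref{prop:finite}, applied to $a_I/a_\TT$, yields $X(\cZ^i)\lesssim1/d(z_i)$ for large $i$. Then $\cZ$ is a zero set, so $X(\cZ^i)$ is finite for the remaining $i$ too, and Theorem \ref{thm:A} applies.

\subsection{A negative result}

We place a dense cluster of points over a short arc below each point of a sparse sequence. Condition (CC) sees only the length of the arc, whereas $X$ also sees the density of the cluster. Dense groups of points are a familiar source of uniqueness sets; compare \cite{Carleson52,NRS}.

\begin{proof}[Proof of Theorem \ref{thm:D}]
We choose integers $\ell_1,q_1,\ell_2,q_2,\dots$ in this order, starting from a large $\ell_1$. With
\[
N_k=2^{\ell_k},\qquad s_k=2\ell_k+N_k+q_k,\qquad m_k=2^{q_k},
\]
we require
\[
m_k\ge10s_k,\qquad2^{N_k}\psi\big(d(1-2^{-m_k})\big)\le2^{-k},\qquad\ell_{k+1}\ge10m_k .
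\]
Let $\xi_k=\exp(2\pi i\,2^{-k})$, and let $L_k$ be the dyadic arc of level $2\ell_k$ with initial point $\xi_k$. The \emph{cluster} $\mathcal C_k$ consists of the $2^{N_k}m_k$ points $(1-2^{-m_k})\eta$, where $\eta$ runs through the initial points of the dyadic subarcs of $L_k$ of level $s_k$. Put
\[
p_k=(1-2^{-\ell_k})\xi_k,\qquad\cZ_k=\mathcal C_k\cup\{p_k\},\qquad\cZ=\bigcup_k\cZ_k .
\]
We have $d\approx m_k$ on $\mathcal C_k$ and $d(p_k)\approx\ell_k$. Hence $\sum_{z\in\cZ}\psi(d(z))/d(z)<\infty$.

\emph{Weak separation.} If two points of $\cZ$ have different moduli, their levels differ by a factor of at least $10$, and (WS) follows from the triangle inequality. Two distinct points $z,z'$ of $\mathcal C_k$ satisfy
\[
e^{\rho(z,z')}\ge\frac{|1-\bar zz'|^2}{(1-|z|^2)^2}\gtrsim2^{2(m_k-s_k)},
\]
so $\rho(z,z')\gtrsim m_k$.

\emph{The capacitary condition.} Take $\gamma=1/2$. The set $S^{1/2}(z)$ lies within distance $C(1-|z|)^{1/2}$ of $z^*$. The distance from $\cZ_k$ to the other blocks is $\gtrsim2^{-k}$, and the points of $\mathcal C_k$ are at mutual distances $\gtrsim2^{-m_k/10}$. So if $\ell_1$ is large, $S^{1/2}(z)$ contains no other point of $\cZ$ when $z\in\mathcal C_k$, and $S^{1/2}(p_k)$ contains only points of $\cZ_k$.

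The arcs $I_z$ with $z\in\mathcal C_k$ lie within distance $C2^{-2\ell_k}$ of $\xi_k$. The disc $\Delta_1(p_k)$ is at distance $\gtrsim2^{-\ell_k}$ from $\xi_k$. A truncated affine function of $\log|z-\xi_k|$ then shows that the capacity in (CC) is $\lesssim1/\ell_k\approx1/d(p_k)$.

\emph{The recursion for $\cZ_k$.} By Lemma \ref{lem:basic}(b), each subarc of $L_k$ of level $s_k$ carries the value
\[
\Phi^{m_k-s_k}(1)\in[1/m_k,\,4/m_k].
\]
From there up to $L_k$, each step of the recursion is the map $t\mapsto2\Phi(t)=t+t/(1+t)$. We have $2\Phi(t)\le2t$ and, by \eqref{eq:inv}, $1/(2\Phi(t))\le1/(2t)+1/4$. After $q_k$ steps the value therefore lies in $[2/3,4]$. Each of the next $N_k$ steps adds between $2/5$ and $1$. Thus
\begin{equation}\label{eq:xL}
\tfrac25N_k\le x_{L_k}\le N_k+4 .
\end{equation}

\emph{$\cZ$ is a zero set.} Since $\Phi(t)\le(t+1)/2$, a further $\ell_k$ steps bring the value down to at most $1+2^{-\ell_k}(N_k+4)\le3$. The point $p_k$ then adds $1$. By Lemma \ref{lem:basic},
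\[
X(\cZ_k)\le\Phi^{\ell_k}(4)\le\frac6{\ell_k},\qquad X(\cZ)\le\sum_k\frac6{\ell_k}<\infty ,
\]
and Corollary \ref{cor:C} applies.

\emph{$\cZ$ is not onto interpolating.} Let $u$ be a Harnack function with $u(p_k)=1$. The point $z=(1-2^{-2\ell_k})\xi_k$ lies in $Q_{L_k}$, and $e^{\rho(p_k,z)}\le2^{\ell_k+1}$. Hence $u(z)^2\ge1/(2N_k)$. The value $x_{L_k}$ is the same for $\mathcal C_k$ as for $\cZ_k$, so Proposition \ref{prop:XleH} and \eqref{eq:xL} give
\[
E(u,\mathcal C_k)\gtrsim u(z)^2x_{L_k}\gtrsim1 .
\]
Therefore $\CapH(p_k,\cZ\setminus\{p_k\})\gtrsim1$, while $d(p_k)\to\infty$. Condition (2) of Theorem \ref{thm:A} fails.
\end{proof}

\subsection*{Concluding remarks}

Theorem \ref{thm:B} determines $\log(1+\kappa)$ up to a constant factor. It therefore gives the order of $\kappa$ when $\kappa$ is bounded, which is the range needed for interpolation, but only the order of $\log\kappa$ when $\kappa$ is large. It would be interesting to have sharper information in the second range. It is also natural to ask whether a recursion like \eqref{eq:rec} describes zero sets and onto interpolation in the weighted Dirichlet spaces between $\cD$ and $H^2$, where the analogue of Theorem \ref{thm:Bishop} is available from \cite{CDH}.

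\end{document}
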